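\documentclass{article}
\usepackage[left=25mm,right=25mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Lk}{\operatorname{Lk}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\wV}{\widetilde{V}}

\begin{document}
\title{Non-trivial cycles of the contactomorphism group of the standard sphere detected by configuration space integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct non-trivial cycles of the contactomorphism group of the standard sphere $S^{2n+1}$ for every $n\geq 2$. A cycle is attached to each chord diagram on a circle, and a counting formula computes its pairing with Kontsevich's configuration space integrals. It follows that the group has infinitely many non-zero rational homotopy groups. Thus Eliashberg's equivalence $\Cont(S^3)\simeq U(2)$ fails in every higher dimension. We also show that the space of long contact embeddings of codimension two has homotopy groups of infinite rank in infinitely many degrees.
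\end{abstract}

\part*{Introduction}

A \textit{contactomorphism} of a cooriented contact manifold $M$ is a diffeomorphism that preserves the contact structure and its coorientation. We denote their group by $\Cont(M)$, and the compactly supported subgroup by $\Cont_c(M)$. The unitary group acts on the standard sphere $S^{2n+1}\subset\mathbb{C}^{n+1}$ by contactomorphisms. The contact analogue of the Smale conjecture asks whether
\[
U(n+1)\longrightarrow \Cont(S^{2n+1})
\]
is a homotopy equivalence, or equivalently whether $\Cont_c(\R^{2n+1})$ is contractible.

For $n=1$ the answer is yes. This was stated by Eliashberg \cite{Eli} in 1992 and proved in full by Eliashberg and Mishachev \cite{EM2}. For general $n$, Casals and Sp\'a\v{c}il \cite{CS} showed that the map is injective on homotopy groups. Eliashberg and Kragh have announced in lectures that stable $h$-cobordism spaces contribute to the homotopy of spaces of Legendrians and related spaces. Those classes occur in degrees that are small compared with the dimension. To our knowledge the question has remained open for $S^5$, and for no fixed $n$ were rational classes of arbitrarily high degree known.

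For diffeomorphisms much more is available. Kontsevich \cite{Kon} defined characteristic classes of framed disk bundles by configuration space integrals, and Watanabe \cite{Wat1,Wat2} evaluated the trivalent ones on families built from Borromean rings. Botvinnik and Watanabe \cite{BW} equipped such families with metrics of positive scalar curvature. For long embeddings, Yoshioka \cite{Yos} first converts a $2$-loop or $3$-loop graph into a chord diagram, and then reads off from the diagram a cycle together with a deformation to the trivial family through immersions. A counting formula shows that a graph cocycle takes on this cycle the coefficient of the original graph. In codimension two this gives homotopy groups of infinite rank; see Irikura \cite{Iri} for higher loop orders.

\bigskip
In this paper we construct similar cycles inside the contactomorphism group, and prove a contact analogue of the codimension two result of \cite{Yos}. Let $\cA_k$ be the real vector space of connected trivalent graphs with $2k$ vertices modulo the AS and IHX relations. It is non-zero for all $k\geq1$.

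\begin{theorem}[Theorem \ref{thm:main}]\label{intro:main}
Let $n\geq2$ and $k\geq1$. Configuration space integrals define a pairing
\[
\cA_k^*\otimes \pi_{k(2n-2)-1}\Cont_c(\R^{2n+1})\longrightarrow\R
\]
which is non-degenerate in the first variable.
\end{theorem}

\begin{coro}[Corollary \ref{cor:sphere}]
Let $n\geq2$.
\begin{itemize}
\item For every $k\geq1$, the cokernel of $\pi_iU(n+1)\to\pi_i\Cont(S^{2n+1})$ has rank at least $\dim\cA_k$ in degree $i=k(2n-2)-1$. For example, $\pi_1\Cont(S^5)$ has rank at least two.
\item For any cooriented contact structure on $S^{2n+1}$, the identity component of the contactomorphism group is not weakly equivalent to a finite complex or to a finite-dimensional Lie group.
\end{itemize}
\end{coro}

Let $\mathcal{E}_n$ be the space of contact embeddings $\R^{2n-1}\to\R^{2n+1}$ that are standard outside a compact set, based at the standard one.

\begin{theorem}[Theorem \ref{thm:codim2}]
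For $n\geq2$ and $k\geq1$, the group $\pi_{k(2n-2)}\mathcal{E}_n$ has infinite rank.
\end{theorem}

Here is an outline of the proof. A chord diagram gives a cyclic chain of handlebodies. Each has a tunnel, through which a $1$-handle of the next one passes. We move each tunnel so that it sweeps out a Whitehead product. The motion can be deformed away in a larger ball, and this deformation is the formal datum needed by Gromov's $h$-principle to make the motion contact. The $h$-principle makes the tunnels very thin, so the $1$-handles no longer fit through them. Since the chain is cyclic, this cannot be repaired by choosing the widths in order. We repair it by a contact embedding that squeezes the middle of a $1$-handle and fixes its ends. Reading the chain around the circle also gives the contact trivializations that turn our cycles into spheres.

The underlying smooth families are variants of Watanabe's claspers \cite{Wat2}. Our normalization of the propagator follows Kuperberg and Thurston \cite{KT} and Lescop \cite{Les}, and the use of cyclic covers is modelled on Garoufalidis and Kricker \cite{GK}. We prove the counting formula for our cycles in full. Our results say nothing about $\pi_0\Cont(S^{2n+1})$.

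\bigskip
Section \ref{sec:prelim} collects the facts we need on contactomorphisms, graphs and tubes. Section \ref{sec:cycles} constructs the cycles. Section \ref{sec:pairing} proves the counting formula and deduces the theorems.

\section{Preliminaries for construction of cycles}\label{sec:prelim}

Throughout, $n\geq2$, $d=2n+1$ and $N=k(d-3)$. Cohomology has real coefficients. Families of compactly supported objects over a compact base are smooth and have a common compact support.

\subsection{Groups of contactomorphisms}

We give $\R^d=\R^3\times\mathbb{C}^{n-1}$ coordinates $(q,p,z,u)$ and the contact structure $\xi=\ker\lambda$, where
\[
\lambda=dz-p\,dq+\tfrac12\sum_i|u_i|^2\,d\arg u_i .
\]
We abbreviate $(p,z,u)$ to $y$, and $D_\rho$ is the ball $|y|\leq\rho$ in $\R^{d-1}$. The $q$-axis is isotropic. Put
\[
K=\{u_1=0\}\cong\R^{2n-1},\qquad M=\R^d\setminus K .
\]
We regard $\mathcal{E}_n$ as the space of embeddings $f:K\to\R^d$, equal to the inclusion outside a compact set, such that $f^*\lambda$ is a positive multiple of $\lambda|_K$.

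A \textit{contact frame} is a conformally symplectic basis of $\xi$ followed by a positively transverse vector. Changes of contact frame form a group $\cG\subset GL_d(\R)$, and $\cG\simeq U(n)$. Let $F$ be the contact framing of $\R^d$ formed by the lifts to $\xi$ of the coordinate fields of $(q,p,u)$, followed by $\partial_z$. It differs from a constant framing by unipotent matrices.

The next proposition is standard.

\begin{prop}\label{prop:standard}
\begin{itemize}
\item[(a)] There is a weak equivalence $U(n+1)\times\Cont_c(\R^d)\to\Cont(S^d)$ extending the inclusion of $U(n+1)$.
\item[(b)] The sequence $\pi_{i+1}\mathcal{E}_n\to\pi_i\Cont_c(M)\to\pi_i\Cont_c(\R^d)$ is exact.
\end{itemize}
\end{prop}

\begin{proof}
We use the contact isotopy extension and neighborhood theorems \cite[\S2.5, \S2.6]{Gei}, whose proofs allow parameters.

(a) Taking the germ at a point $x$ is a fibration with fiber $\Cont_c(S^d\setminus x)$, and $S^d\setminus x$ is contactomorphic to $\R^d$ \cite[Proposition 2.1.8]{Gei}. Conjugation by the dilations $(q,p,z,u)\mapsto(sq,sp,s^2z,su)$ shows that the space of germs is equivalent to the bundle of contact frames of $S^d$. The orbit map from $U(n+1)$ to this bundle is an equivalence.

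(b) Restriction $\Cont_c(\R^d)\to\mathcal{E}_n$ is a fibration whose fiber is the pointwise stabilizer of $K$. The space of germs along $K$ of elements of the stabilizer is equivalent to the space of compactly supported symplectic automorphisms of the normal bundle. This is $\Omega^{2n-1}U(1)$, which is contractible. So the stabilizer is equivalent to $\Cont_c(M)$.
\end{proof}

For $l\geq1$, the map $u_1=\varrho e^{i\theta}\mapsto l^{-1/2}\varrho e^{il\theta}$ is an $l$-fold covering $\pi_l:M\to M$ that preserves $\lambda$. Since $M\cong S^1\times\R^{d-1}$, every element of $\Cont_c(M)$ has a unique compactly supported lift. Extending the lift by the identity gives a homomorphism
\[
\Lambda_l:\Cont_c(M)\longrightarrow\Cont_c(\R^d).
\]

\subsection{Graphs and chord diagrams}

Trivalent graphs are connected unless stated otherwise, may have multiple edges, and carry a cyclic order at each vertex. A \textit{weight system} is an element $w\in\cA_k^*$.

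\begin{definition}
A \textit{chord diagram} $C$ of order $k$ is a partition of $\mathbb{Z}/2k$ into $k$ ordered pairs, each consisting of a \textit{tail} and a \textit{head}. Its graph $\Gamma_C$ has vertex set $\mathbb{Z}/2k$, an edge from each $v$ to $v+1$, and an edge for each pair. We put $m_v=0$ for a tail and $m_v=d-3$ for a head.
\end{definition}

\begin{lemma}\label{lem:span}
The graphs $\Gamma_C$ span $\cA_k$, and $\cA_k\neq0$.
\end{lemma}

\begin{proof}
Choose an embedded cycle in a trivalent graph. If it misses a vertex, then some edge joins it to a vertex outside it. The IHX relation at that edge expresses the graph by two graphs with longer embedded cycles. Induction gives the first claim. The $\mathfrak{so}_3$ weight system takes the value $\pm3\cdot2^k$ on the diagram whose chords join consecutive vertices.
\end{proof}

\subsection{Families of tubes}

Put $I=[-1,1]$ and $T_\rho=I\times D_\rho$. We write $S^m=\R^m\cup\{\infty\}$, and orient $S^0$ as $[0]-[\infty]$. Let $A\subset M$ be a compact submanifold of codimension zero, with corners. Suppose that $A$ contains a contact copy of $T_1$ whose ends $\partial I\times D_1$ lie in $\partial A$.

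\begin{definition}
A \textit{family of tubes} in $A$ is a family of embeddings $e_b:T_{2\rho}\to A$, $b\in S^m$. It must equal the inclusion near the ends and for $b$ near $\infty$, and it must map the complement of the ends into the interior of $A$. It is \textit{contact} if every $e_b$ is a contact embedding.
\end{definition}

The cores $e_b(I\times0)$ sweep out a class $[e]\in\pi_{m+1}(A)$. The derivative of $e_b$ along the core, written in the framing $F$, is a compactly supported map
\[
De:\R^m\times(-1,1)\longrightarrow GL_d(\R).
\]
It has values in $\cG$ if $e$ is contact. Homotopies of $De$ are compactly supported.

We use Gromov's $h$-principle for subcritical isotropic embeddings \cite{Gro}, \cite[Theorem 12.4.1]{EM1}, in the following form. A \textit{formal isotropic arc} is an embedded arc with a homotopy of nowhere zero vector fields along it, from its velocity to a field in $\xi$. In a contact manifold of dimension at least five, every compact family of formal isotropic arcs can be deformed to a family of isotropic arcs with constant homotopies. The deformation can be kept fixed near the ends of the arcs and near a closed set of parameters, if the family is already of this kind there.

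\begin{lemma}\label{lem:hprinciple}
Let $e$ be a family of tubes such that $De$ is null-homotopic in $GL_d(\R)$. After decreasing $\rho$, the family $e$ is homotopic to a contact family $e'$ such that $De'$ is null-homotopic in $\cG$.
\end{lemma}

\begin{proof}
Consider families of arcs $f_b$ with paths of isomorphisms $L^s:T_{(q,0)}M\to T_{f_b(q)}M$, $s\in[0,1]$, such that $L^0\partial_q=f_b'$ and $L^1$ preserves contact frames. The hypothesis gives such a family, with $L^0=de_b$ and with $L^1$ taking $F$ to $F$.

The fields $L^s\partial_q$ make the $f_b$ formal isotropic arcs. Deform them to isotropic arcs by the $h$-principle. Evaluation at $\partial_q$ gives fibrations $GL_d(\R)\to\R^d\setminus0$ and $\cG\to\R^{2n}\setminus0$. So the deformation lifts, first to $L^1$ and then to all $L^s$. At its end, $f_b$ is isotropic and $L^s\partial_q=f_b'$ for all $s$.

The isotropic neighborhood theorem \cite[Theorem 2.5.8]{Gei}, applied with parameters and relative to the fixed part, extends $f_b$ to contact embeddings $e'_b$ of a thin tube. We can require that $de'_b$ and $L^1$ induce the same map of conformal symplectic normal bundles. They then differ by elements of a contractible subgroup of $\cG$. Since $L^1$ was deformed within $\cG$ from the identity matrix, $De'$ is null-homotopic in $\cG$. The path $L^s$ shows that the framed cores of $e'$ and $e$ are homotopic families. Uniqueness of tubular neighborhoods finishes the proof.
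\end{proof}

\section{Construction of cycles of contactomorphisms}\label{sec:cycles}

Fix a chord diagram $C$ of order $k$ and an integer $r\geq1$. We shall construct a class
\[
\sigma_r(C)\in\pi_NB\Cont_c(M)=\pi_{N-1}\Cont_c(M).
\]

\subsection{The handlebodies $A_v$}

For each vertex $v$, choose round spheres $h_v\cong S^1$ and $c_v\cong S^{m_v+1}$ that bound disjoint disks in the interior of $D_2\setminus D_1$. Let $P_v\subset D_2$ be the boundary connected sum of $D_1$ with tubular neighborhoods of these spheres. Then $P_v\simeq h_v\vee c_v$.

Choose $2k$ disjoint contact copies of the box $[-3,3]\times D_2$ in one ball of $M$. This is possible by dilation. In the box of $v$, put
\[
N_v=[-3,3]\times D_1,\qquad A_v=I\times P_v,
\]
and place $h_v$ and $c_v$ at the level $q=0$. We call $I\times D_1$ the \textit{$0$-handle} of $A_v$.

Now make the $1$-handles thin and move their cores by band sums.
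\begin{itemize}
\item Sum $h_{v+1}$ with a circle formed by the axis of $N_v$ and an arc outside the box.
\item For each chord, sum the circle $c_v$ of its tail with a meridian of the $(d-2)$-sphere $c_{v'}$ of its head.
\end{itemize}
Choose the bands disjoint, and away from the sets $N_v$ and the spanning disks of the $(d-2)$-spheres. Let the band of $h_1$ wind $r$ times around $K$, and keep the other bands in the chosen ball. Each circle that we add bounds a disk disjoint from the handlebody being moved. So each $A_v$ is moved by a smooth isotopy that fixes its $0$-handle. We obtain the following.
\begin{itemize}
\item[(A1)] $A_v\cap N_v$ is the $0$-handle of $A_v$. The \textit{neck} $A_{v+1}\cap N_v$ lies in $[-3,3]\times D_{1/4}$ and contains the axis as a part of $h_{v+1}$. The handlebodies meet each other only in the necks, and no other handlebody meets $N_v$.
\item[(A2)] The $(d-2)$-sphere of a head bounds a disk in $M$ which meets all our circles in a single transverse point. This point is on the circle $c_v$ of the corresponding tail.
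\item[(A3)] $A_v=j_v(I\times P_v)$ for a smooth embedding $j_v:I\times D_2\to M$ that is the identity on the $0$-handle. We call its image $Q_v$.
\end{itemize}

\begin{prop}\label{prop:tubes}
After changing the $A_v$ by an isotopy that preserves (A2) and (A3), there are $\rho>0$ and contact families of tubes $e_v$ in $A_v$, parametrized by $S^{m_v}$, with the following properties.
\begin{itemize}
\item[(E1)] The handlebodies meet only in the necks, and $A_{v+1}$ meets the $0$-handle of $A_v$ only in $I\times\operatorname{int}D_\rho$.
\item[(E2)] $[e_v]$ is the Whitehead product $[h_v,c_v]$. For a tail this is a commutator.
\item[(E3)] $De_v$ is null-homotopic in $\cG$.
\item[(E4)] $e_v$ is homotopic to the constant family through smooth families of tubes in $Q_v$.
\end{itemize}
\end{prop}

\begin{proof}
Represent $[h_v,c_v]$ by a map $\gamma:\R^{m_v}\times(-1,1)\to\operatorname{int}P_v$ that vanishes outside a compact set. For small $\rho$, the formula
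\[
e^s_b(q,y)=j_v\bigl(q,\ y+s\gamma(b,q)\bigr),\qquad s\in[0,1],
\]
defines families of tubes in $Q_v$. The family $e^0$ is constant and $e^1$ lies in $A_v$. In particular $De^1$ is null-homotopic. Lemma \ref{lem:hprinciple}, applied in $A_v$, gives contact families satisfying (E2)--(E4). We take the same $\rho$ for all $v$.

It remains to arrange (E1) without changing $\rho$. For a positive function $g(q)$, put
\[
\psi_g(q,p,z,u)=(q,\ gp+g'z,\ gz,\ \sqrt{g}\,u).
\]
A direct calculation gives $\psi_g^*\lambda=g\lambda$. Choose $g:[-3,3]\to(0,1]$ with $|g'|\leq1$, equal to $1$ near $\pm3$ and to $\rho^2$ on $I$. Then $\psi_g$ maps $[-3,3]\times D_{1/4}$ into $[-3,3]\times D_{1/2}$, and maps $I\times D_{1/4}$ into $I\times D_{\rho/4}$. It fixes the axis.

Let $\psi_v:A_v\to M$ be $\psi_g$ on the neck $A_v\cap N_{v-1}$ and the identity elsewhere. It is a contact embedding that fixes the $0$-handle of $A_v$. Interpolating between $g$ and $1$ gives a contact isotopy from $\psi_v$ to the inclusion. Replace $A_v$ by $\psi_v(A_v)$ and $e_v$ by $\psi_ve_v$, and transport $j_v$ by smooth isotopy extension. This preserves (E2)--(E4) and achieves (E1).
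\end{proof}

\subsection{The bundle $E$}

We call $T_\rho\subset A_v$ the \textit{tunnel} of $v$. For $b\in S^{m_v}$ put
\[
V_v(b)=A_v\setminus e_{v,b}(I\times\operatorname{int}D_\rho),\qquad V_v=V_v(\infty).
\]
The $V_v$ are disjoint by (E1). The $V_v(b)$ form a bundle $\wV_v\to S^{m_v}$. A collar of $\partial V_v$ is identified with a collar of $\partial V_v(b)$ by the identity near $\partial A_v$, and by $e_{v,b}$ near the wall of the tunnel. These identifications are contact.

\begin{definition}
Let $B=\prod_vS^{m_v}$, a closed oriented manifold of dimension $N$. The fiber of $E\to B$ over $(b_v)_v$ is the contact manifold obtained from $M$ by replacing each $V_v$ with $V_v(b_v)$.
\end{definition}

Give $V_v(b)$ the contact framing that equals $F$ outside $e_{v,b}(T_{2\rho})$, equals $(e_{v,b})_*F$ near the wall of the tunnel, and follows the null-homotopy of (E3) in between. With $F$ on the rest of $M$, this defines a fiberwise contact framing $\tau$ of $E$.

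\begin{lemma}\label{lem:brunnian}
Over the set of $b\in B$ that have some coordinate near $\infty$, the bundle $E$ has a contact trivialization which is the identity outside $\bigcup A_v$. In each of these fibers, $\tau$ is homotopic to $F$ through contact framings that equal $F$ outside $\bigcup A_v$.
\end{lemma}

\begin{proof}
Suppose that $V_{v+1}$ has not been replaced. Then the whole tunnel of $v$ lies in the fiber. The inclusion of $V_v(b_v)$ and the map $e_{v,b_v}$ on the tunnel give a contactomorphism
\[
V_v(b_v)\cup T_\rho\longrightarrow A_v
\]
which is the identity near $\partial A_v$. Only $V_v$ and $V_{v+1}$ meet $A_v$. So this map extends by the identity to a contactomorphism $\Phi_v$ onto the manifold in which $V_v$ has not been replaced either. The null-homotopy of (E3) deforms the transported framing on $A_v$ to $F$.

If $b_a$ is near $\infty$, apply $\Phi_{a-1},\Phi_{a-2},\dots,\Phi_{a+1}$ in this order. Suppose that $b_{a'}$ is also near $\infty$. Then $\Phi_a$ and $\Phi_{a'}$ are identities. The two composites starting at $a$ and at $a'$ consist of the same two blocks in opposite orders. The blocks have disjoint supports, because only consecutive handlebodies meet. So the composites agree.
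\end{proof}

\subsection{The classes $\sigma_r(C)$ and their lifts}

Let $B_0\cong(S^{d-3})^k$ be the component of $B$ on which every tail has coordinate $0$. By Lemma \ref{lem:brunnian}, $E$ is trivial over the other components. Over $B_0$ it is trivialized outside a compact subset of $(\R^{d-3})^k=\R^N$. By Gray stability it is a bundle with structure group $\Cont_c(M)$. Hence it descends to $S^N=\R^N\cup\{\infty\}$.

\begin{definition}
The class $\sigma_r(C)\in\pi_NB\Cont_c(M)$ is the class of this bundle over $S^N$.
\end{definition}

The homomorphism $\Lambda_l$ turns $E$ into a bundle $E_l\to B$ with fiber $\R^d$. The ball $Q_v$ has $l$ disjoint lifts under $\pi_l$. So $E_l$ is obtained from $\R^d$ by replacing all $l$ lifts of each $V_v$, with the same parameter $b_v$. We say that these lifts have \textit{color} $v$.

Each lift satisfies (E2)--(E4). For (E3), note that $F$ and $\pi_l^*F$ are homotopic contact framings on a ball. We frame $E_l$ as we framed $E$. The proof of Lemma \ref{lem:brunnian}, including the statement on framings, applies to $E_l$ when all lifts of $\Phi_v$ are performed together.

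The reduced homology of $V_v$ has the basis $h_v,c_v,t_v$, where the $(d-2)$-sphere $t_v=\{0\}\times\partial D_\rho$ is the meridian of the tunnel. Let $G_l$ be the possibly disconnected graph with one vertex for each lifted handlebody, and with one edge for each circle and $(d-2)$-sphere of these bases that link in $\R^d$.

\begin{lemma}\label{lem:linking}
The non-zero linking numbers are $\pm1$, and $G_l$ is an $l$-fold covering of $\Gamma_C$. If $l$ divides $r$, the covering is trivial. Otherwise no component of $G_l$ maps isomorphically to $\Gamma_C$.
\end{lemma}

\begin{proof}
By (A1) and (A2), each $(d-2)$-sphere bounds a disk in $M$ that meets the circles exactly once. The sphere $t_v$ is paired in this way with $h_{v+1}$, and a head with its tail. The disks lift, so they compute the linking numbers of the lifts. Thus $G_l$ is the pull-back of $\pi_l$ along the natural map $\Gamma_C\to M$. The winding number around $K$ pulls back to $\pm r$ times the class dual to the edge from $2k$ to $1$. That edge is non-separating, so its dual class is primitive.
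\end{proof}

\section{Non-triviality of the cycles}\label{sec:pairing}

\subsection{Review of configuration space integrals}

Let $X\to Y$ be a smooth $\R^d$-bundle with compactly supported structure group, and with a vertical framing that is constant near infinity. Let $C_2(X)$ be the fiberwise Fulton--MacPherson compactification of the space of pairs of distinct points, with the diagonal and infinity blown up. The framing gives a Gauss map $\phi:\partial C_2(X)\to S^{d-1}$.

A \textit{propagator} is a closed $(d-1)$-form $\omega$ on $C_2(X)$ that changes sign when the two points are exchanged, and restricts on the boundary to the pull-back by $\phi$ of the unit volume form. Let $Y$ be closed, oriented and of dimension $N$. For a weight system $w$, put
\[
I_w(X)=\sum_\Gamma\frac{w(\Gamma)}{|\Aut\Gamma|}\int_{C_\Gamma(X)}\bigwedge_{\varepsilon\in \mathrm{Edges}(\Gamma)}\omega_\varepsilon .
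\]
The sum is over trivalent graphs with $2k$ vertices and no loop edges. The space $C_\Gamma(X)$ is the total space of fiberwise configurations of the vertices, and $\omega_\varepsilon$ is $\omega$ evaluated at the ends of $\varepsilon$. With the usual orientation convention, each summand is independent of the labeling of $\Gamma$.

\begin{theorem}[Kontsevich \cite{Kon}; see Watanabe \cite{Wat1}]\label{thm:kontsevich}
For odd $d\geq5$, propagators exist. The number $I_w(X)$ is independent of the propagator, and is the value on $[Y]$ of a real characteristic class of degree $N$ of framed bundles.
\end{theorem}

A contact framing equal to $F$ near infinity gives a framing of this kind: far outside the supports, deform $F$ to a constant framing through unipotent matrices. Let $\mathcal{B}$ be the classifying space of $\Cont_c(\R^d)$-bundles with such a contact framing. We take the component containing $(\R^d,F)$.

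The fiber of $\mathcal{B}\to B\Cont_c(\R^d)$ is a union of components of $\Omega^dU(n)$. Its homotopy groups are finite, since $\pi_iU(n)$ is finite for $i\geq2n$. So the map of universal covers is a rational equivalence, and the class of Theorem \ref{thm:kontsevich} defines a homomorphism
\[
I_w:\pi_NB\Cont_c(\R^d)\longrightarrow\R .
\]

By Lemma \ref{lem:brunnian}, the framed bundle $E_l$ gives a map $B\to\mathcal{B}$. Each component of $B$ is simply connected, so it lifts to the universal cover. In the universal cover of $B\Cont_c(\R^d)$, the class $[B_0]$ becomes the Hurewicz image of $\Lambda_l\sigma_r(C)$, and the other components become zero. Therefore
\begin{equation}\label{eq:reduce}
I_w(\Lambda_l\sigma_r(C))=I_w(E_l).
\end{equation}

\subsection{The counting formula}

\begin{theorem}[Counting formula]\label{thm:counting}
There is a sign $\epsilon$, independent of $w$ and $l$, such that
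\[
I_w(\Lambda_l\sigma_r(C))=
\begin{cases}
\epsilon\, l\, w(\Gamma_C)&\text{if $l$ divides $r$},\\
0&\text{otherwise}.
\end{cases}
\]
\end{theorem}

We need some notation. Let $V$ be one of the lifted handlebodies. We write $A,Q,e,m,h,c,t$ and $\wV\to S^m$ for its data. Let $E_V\to S^m$ be the framed $\R^d$-bundle in which only $V$ is replaced.

A closed form $\tilde a$ on $\wV$ is a \textit{companion} of a closed form $a$ on $V$ if it agrees with the pull-back of $a$ near $\partial\wV=S^m\times\partial V$. The proof of Theorem \ref{thm:counting} rests on the next two lemmas.

\begin{lemma}\label{lem:triple}
Every closed form on $V$ has a companion. There are closed forms $a_h,a_c,a_t$ on $V$, representing the basis dual to $h,c,t$, and companions of them such that
\[
\int_{\wV}\tilde a_h\wedge\tilde a_c\wedge\tilde a_t=\pm1 .
\]
\end{lemma}

We choose these forms once for each color and use them on all its lifts.

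\begin{lemma}\label{lem:normal}
The bundle $E_l$ has a propagator $\omega$ with the following properties.
\begin{itemize}
\item[(i)] On pairs of points that lie in no handlebody of color $v$, the form $\omega$ is pulled back along the projection that forgets $b_v$.
\item[(ii)] On pairs with one point in $\wV$ and one in a different $\wV'$,
\[
\omega=\sum_{x,x'}\Lk(x,x')\,\tilde a_x\wedge\tilde a_{x'} .
\]
Here $x$ and $x'$ run over basis elements of $V$ and $V'$ whose dimensions add up to $d-1$, and $\Lk(x,x')$ is the degree of the Gauss map on $x\times x'$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:counting}]
By \eqref{eq:reduce} we must compute $I_w(E_l)$. We use the propagator of Lemma \ref{lem:normal}, and divide $C_\Gamma(E_l)$ into regions according to the handlebodies that contain the vertices.

Suppose that on some region no vertex lies in a handlebody of color $v$. By (i), the region is a product with $S^{m_v}$ and the integrand is pulled back from the other factor. Its integral is zero: by dimension if $m_v>0$, and by cancellation of the two points if $m_v=0$.

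There are $2k$ vertices and $2k$ colors. So each remaining region has exactly one vertex of each color, and is a product of $2k$ manifolds $\wV$. Expand the integrand by (ii). Each factor $\wV$ receives three of the forms $\tilde a_h,\tilde a_c,\tilde a_t$. Their degrees are $1$ or $d-2$, hence odd, so a term with a repeated form vanishes.

The surviving terms therefore correspond to the isomorphisms from $\Gamma$ onto a component of $G_l$ containing each color once. By Lemma \ref{lem:triple} each has integral $\pm1$. Since $w(\Gamma)$ times the integral is independent of the labeling, the $|\Aut\Gamma|$ isomorphisms onto a given component contribute equally. Their total contribution to $I_w(E_l)$ is $\pm w(\Gamma_C)$. The sign depends only on the linking numbers and the triple integrals, which are the same for all such components and all $l$. Lemma \ref{lem:linking} counts the components.
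\end{proof}

Both lemmas use the following one.

\begin{lemma}\label{lem:local}
Let $\omega_0$ be a propagator of $(\R^d,F)$. Then $E_V$ has a propagator $\omega_V$ that equals $\omega_0$ near the set of pairs with both points outside the interior of $\wV$.
\end{lemma}

\begin{proof}
Let $W$ be the union of $\R^d\setminus V$ with a thin closed collar of $\partial V$ in $V$. Then $E_V$ contains $S^m\times W$ with the framing $F$. Take any propagator $\omega$ of $E_V$. On pairs in $W$, the form $\omega-\omega_0$ vanishes on $\partial C_2$. It defines a class in the middle term of the exact sequence
\[
H_c^{d-2}(S^m\times\Delta_W)\to H_c^{d-1}\bigl(S^m\times(W^2\setminus\Delta_W)\bigr)\to H_c^{d-1}(S^m\times W^2).
\]
The exchange of points acts by $-1$ on this class and trivially on the first term. So the class vanishes if its image in the last term does.

By Alexander duality, $H_c^*(W)$ lies in degrees $1$ and $d-2$. It is detected by the cycles outside $A$ together with one circle $\ell$, which we choose to meet $Q$ exactly in a straight segment of the tunnel. Let $\ell'$ be a parallel copy of $\ell$. By the K\"unneth formula, it suffices to integrate $\omega-\omega_0$ over $\{\infty\}\times Z\times Z'$ and $S^m\times Z\times Z'$, for disjoint cycles $Z,Z'$ of these kinds.

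On $\{\infty\}\times Z\times Z'$ both forms give the linking number. On $S^m\times Z\times Z'$ the integral of $\omega_0$ is zero. To integrate $\omega$, identify $E_V$ with $S^m\times\R^d$ as in Lemma \ref{lem:brunnian}. Then $\ell$ and $\ell'$ move by $e$, and the cycles outside $A$ stay fixed. The integral is the degree of the Gauss map $S^m\times Z\times Z'\to S^{d-1}$. There are three cases.
\begin{itemize}
\item If neither cycle moves, the degree is zero.
\item If one cycle moves, the degree is, up to sign, the linking number of the other with $[e]$. It is zero, since by (E2) the class $[e]$ is null-homologous in $A$.
\item If the cycles are $\ell$ and $\ell'$, the degree is zero by (E4).
\end{itemize}

So $\omega-\omega_0=d\eta$ on pairs in $W$, where $\eta$ vanishes on $\partial C_2$ and changes sign under the exchange. Multiply $\eta$ by a symmetric function that cuts it off within the collar, and subtract the differential of the product from $\omega$.
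\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:triple}]
Constants have companions. An exact form has one, obtained by cutting off a primitive in a collar. By Alexander duality, every class of positive degree on $V$ is represented by $\int_Z\omega_0$, for a cycle $Z$ outside $V$. This form has the companion $\int_Z\omega_V$. This proves the first claim.

Let $a_h$ and $a_c$ be Thom forms on $A$ of the cocores of the two handles. They have disjoint supports and vanish on the $0$-handle. Their pull-backs by $e$ are compactly supported closed forms on $U\times D_{2\rho}$, where $U=\R^m\times(-1,1)$. The compactly supported cohomology of this space is detected by integration over $U$. Since $[e]$ is null-homologous,
\[
e^*a_h=df_h,\qquad e^*a_c=df_c
\]
for compactly supported forms $f_h$ and $f_c$.

The form $f_h\wedge df_c$ is closed, and its integral over $U$ is the Hopf invariant of $[e]$. That is, it is the value of the product of the two classes on the top cell of the mapping cone of $[e]:S^{m+1}\to h\vee c$. By (E2) this cone is $h\times c$. So the integral is $\pm1$.

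Let $\chi(|y|)$ be $0$ near $\rho$ and $1$ near $2\rho$. On the shell $\rho\leq|y|\leq2\rho$ around the moving tunnel, put
\[
\tilde a_h=d(\chi f_h),\qquad \tilde a_c=d(\chi f_c).
\]
On the rest of $\wV$ use $a_h$ and $a_c$. These forms are companions, and their product is supported in the shell. Choose any $a_t$ in the required class and any companion $\tilde a_t$. By Stokes' theorem,
\[
\int_{\wV}\tilde a_h\wedge\tilde a_c\wedge\tilde a_t
=\pm\int_{U\times\partial D_{2\rho}}f_h\wedge df_c\wedge\tilde a_t
=\pm\int_Uf_h\wedge df_c\,\int_t a_t=\pm1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:normal}]
Whenever we cut off a primitive below, we work on slightly enlarged handlebodies and cut off in the added collars. Every change on a product of two handlebodies is accompanied by the corresponding change on the exchanged product.

Start with a propagator $\omega_0$ of $(\R^d,F)$. On $V\times V'$ it is cohomologous to $\sum\Lk(x,x')\,a_x\wedge a_{x'}$. After adding exact forms, we may assume that it equals this sum for all $V\neq V'$. Choose the $\omega_V$ by Lemma \ref{lem:local}.

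On $\wV\times V'$ consider the closed form
\[
\delta=\omega_V-\sum\Lk(x,x')\,\tilde a_x\wedge a_{x'} .
\]
It vanishes near $\partial\wV\times V'$. We claim that its relative class is zero.

The fibers of $\wV$ have homology in degrees $0,1,d-2$. By duality and the Serre spectral sequence, $H^*(\wV,\partial\wV)$ lies in the degrees $\{2,d-1,d\}+\{0,m\}$. Since $d\geq5$, these include neither $1$ nor $d-2$. So the class of $\delta$ lies in $H^{d-1}(\wV,\partial\wV)\otimes H^0(V')$, and it is enough to consider its restriction $\omega_V(\,\cdot\,,o)$ for one point $o\in V'$.

Join $o$ to infinity by a path outside $V$. Integrating $\omega_V$ along the path gives a primitive $\eta$ of $\omega_V(\,\cdot\,,o)$ on $\wV$. Integrating $\omega_0$ gives a primitive $\eta_0$ of $\omega_0(\,\cdot\,,o)=0$ on $V$. Thus $\eta_0$ is closed, and it agrees with $\eta$ near the boundary. Subtracting a companion of $\eta_0$ from $\eta$ gives a primitive that vanishes near $\partial\wV$. This proves the claim.

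We can therefore change $\omega_V$ by exact forms so that $\delta=0$ for every $V'$, while keeping the conclusion of Lemma \ref{lem:local}. Now define $\omega$ by the formula in (ii) when the two points lie in different handlebodies. Define it by $\omega_V$ when $\wV$ is the only handlebody containing either point, and by $\omega_0$ when there is none. The definitions agree near their common boundaries, so $\omega$ is a propagator. It satisfies (i) and (ii) by construction.
\end{proof}

\subsection{Non-triviality in the standard sphere}

\begin{theorem}[Theorem \ref{intro:main}]\label{thm:main}
The pairing $(w,\sigma)\mapsto I_w(\sigma)$ between $\cA_k^*$ and $\pi_{N-1}\Cont_c(\R^d)$ is non-degenerate in the first variable.
\end{theorem}

\begin{proof}
If $I_w=0$, then $w(\Gamma_C)=0$ for all $C$, by Theorem \ref{thm:counting} with $l=r=1$. Lemma \ref{lem:span} gives $w=0$.
\end{proof}

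\begin{coro}\label{cor:sphere}
The cokernel of $\pi_{N-1}U(n+1)\to\pi_{N-1}\Cont(S^d)$ has rank at least $\dim\cA_k\geq1$. For any cooriented contact structure on $S^d$, the contactomorphism group has infinitely many non-zero rational homotopy groups. Hence its identity component is not weakly equivalent to a finite complex or to a finite-dimensional Lie group.
\end{coro}

\begin{proof}
The first claim follows from Theorem \ref{thm:main} and Proposition \ref{prop:standard}(a).

Let $k\geq2$. Then $N+d-1>2d-3$, so $\pi_{N+d-1}SO(d)$ and $\pi_{N+d}SO(d)$ are finite. Forgetting the framing of a smooth bundle is therefore a rational isomorphism on $\pi_N$ of the classifying spaces. So $I_w$ factors through $\pi_{N-1}\Diff_c(\R^d)$. This group injects into $\pi_{N-1}\Diff(S^d)$, because $\Diff(S^d)\simeq O(d+1)\times\Diff_c(\R^d)$. Thus a class with $I_w\neq0$, placed in a Darboux ball of any contact structure on $S^d$, has infinite order.

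Finally, a connected finite $H$-space has only finitely many non-zero rational homotopy groups, by Hopf's theorem.
\end{proof}

\subsection{Non-triviality in codimension two}

\begin{theorem}\label{thm:codim2}
The groups $\pi_{N-1}\Cont_c(M)$ and $\pi_N\mathcal{E}_n$ have infinite rank.
\end{theorem}

\begin{proof}
By Proposition \ref{prop:standard}(b), it suffices to show that the kernel of $\Lambda_1$ on $\pi_{N-1}$ has infinite rank.

A class $\sigma\in\pi_{N-1}\Cont_c(\R^d)$ is supported in a round ball. A contact embedding of this ball into $M$ gives a class $\iota\sigma\in\pi_{N-1}\Cont_c(M)$. The image ball has $l$ disjoint lifts, and any two contact embeddings of the ball into $\R^d$ are contact isotopic. Hence $\Lambda_l\iota\sigma=l\sigma$.

Choose $C$ and $w$ with $w(\Gamma_C)=1$. For each prime $r$ put
\[
\beta_r=\epsilon_r\bigl(\sigma_r(C)-\iota\Lambda_1\sigma_r(C)\bigr),
\]
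where $\epsilon_r$ is the sign in Theorem \ref{thm:counting}. Then $\Lambda_1\beta_r=0$, and for every prime $l$,
\[
I_w(\Lambda_l\beta_r)=l\,(\delta_{lr}-1).
\]
Suppose that $\sum n_r\beta_r=0$ is a finite relation. Taking a prime $l$ that does not occur in it gives $\sum n_r=0$. Taking $l=r$ then gives $n_r=0$. So the $\beta_r$ are linearly independent.
\end{proof}

\end{document}
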